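\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The multi-channel problem with measurable coefficients]{Unique continuation and global determination of the conformal structure for the multi-channel Gel'fand-Calder\'on problem with measurable coefficients in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional system $-\dv(\sigma\nabla\psi)+v\psi=0$, where $\sigma$ is a real bounded measurable conductivity and $v$ is a complex matrix-valued potential of class $L^p$, $p>1$. We prove that this system has the strong unique continuation property. We also prove that its solutions have subharmonic exponential growth rates, exactly as holomorphic functions do. As a consequence, the Dirichlet-to-Neumann map at one energy, measured on any boundary arc, determines the underlying surface and the conformal class of $\sigma$. No smallness or self-adjointness of $v$ is assumed.
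\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected orientable smooth surface with non-empty boundary, for instance the closure of a smooth bounded planar domain, and fix a smooth metric on it. By a \emph{conductivity} we mean a measurable field $\sigma$ of real symmetric endomorphisms of the tangent planes such that $\Lambda^{-1}\le\sigma\le\Lambda$ for a constant $\Lambda$. Let $v\in L^p(M,M_n(\C))$, $p>1$. We consider the multi-channel equation
\begin{equation}\label{equa}
L\psi:=-\dv(\sigma\nabla\psi)+v\psi=0,\qquad \psi:M\to\C^n,
\end{equation}
under the hypothesis that
\begin{equation}\label{direig}
L\psi=0 \text{ has no non-zero solution in } H^1_0(M,\C^n).
\end{equation}
Let $\Gamma\subset\partial M$ be a non-empty open arc. The Dirichlet-to-Neumann map on $\Gamma$ is given by
\begin{equation}
\langle\Phi f,g\rangle=\int_M\big(\sigma\nabla\psi\cdot\nabla\phi+v\psi\cdot\phi\big)\,dA .
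\end{equation}
Here $f,g\in H^{1/2}(\partial M,\C^n)$ have compact support in $\Gamma$, $\psi$ is the solution of \eqref{equa} with trace $f$, and $\phi$ is any $H^1$ function with trace $g$.
\smallskip

{\bf Problem 1.} From $\Phi$, recover $M$, $\sigma$ and $v$, up to changes of variables and of gauge.
\smallskip

For $\sigma=I$, planar $M$ and data on the whole boundary, this problem was solved by Bukhgeim \cite{B} for $n=1$, and by Novikov and Santacesaria \cite{NS} for $C^1$ matrix potentials. The scalar result is now known for all $p>1$ \cite{CW,F}. When $\sigma$ is smooth, there are results for partial data \cite{IUY,GT}, for systems \cite{AGTU,IY}, and for an unknown conformal structure \cite{LU,Be,CLT}. For measurable $\sigma$, Astala and P\"aiv\"arinta \cite{AP} solved the planar problem with $v=0$; the anisotropic case is in \cite{ALP}.

In the acoustic tomography which motivates \cite{NS}, the density is discontinuous, the medium absorbs and the modes are coupled (see section \ref{sec3d}). One is thus led to a measurable $\sigma$ together with a complex or matrix-valued $v$. To the best of our knowledge, even unique continuation for \eqref{equa} has been open in this setting, already for $n=1$ and a bounded complex potential.

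The reason is that neither classical method applies. Weighted estimates in the tradition of Carleman \cite{C} allow systems, but require regularity of $\sigma$. The method of Bers and Nirenberg \cite{BN}, completed by Alessandrini \cite{Al}, allows measurable $\sigma$, but requires a single real equation. One divides by a positive solution and obtains the real part of a quasiregular map. For complex $v$, the same division produces a complex conductivity.

Our first result settles this question. We consider functions $\psi\in H^1_{\rm loc}(D,\C^n)$ for which $\dv(\sigma\nabla\psi)$ is locally integrable and
\begin{equation}\label{ineq}
|\dv(\sigma\nabla\psi)|\le W|\psi|\quad\text{a.e. in } D,\qquad W\in L^p_{\rm loc}(D),\quad p>1 .
\end{equation}
Such functions are continuous. We say that $\psi$ vanishes to infinite order at $a$ if $\psi(x)=O(|x-a|^k)$ for every $k$.

\begin{theo}\label{theo1}
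Let $D\subset\R^2$ be open and connected, let $\sigma$ be a conductivity on $D$, and let $\psi$ satisfy \eqref{ineq}. If $\psi$ vanishes to infinite order at a point, or vanishes on a set of positive measure, then $\psi\equiv0$.
\end{theo}

A conductivity defines a complex structure, in whose holomorphic coordinates it is a scalar function (see section \ref{secpre}). If $\sigma$ is scalar to begin with, this is the standard structure. The next theorem says that exponential growth is governed by this structure alone.

\begin{theo}\label{theo2}
Let $D$, $\sigma$, $W$ be as above. Let $\psi_k:D\to\C^{n_k}$ satisfy \eqref{ineq}, let $t_k\to+\infty$, and suppose that the functions $t_k^{-1}\log|\psi_k|$ are locally uniformly bounded above. Then
\begin{equation}\label{defphi}
\varphi(x)=\limsup_{k\to\infty,\ x'\to x}\ t_k^{-1}\log|\psi_k(x')|
\end{equation}
is either identically $-\infty$ or subharmonic for the complex structure of $\sigma$.
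\end{theo}

\begin{rem}
Theorem \ref{theo1} is false for $p=1$, even for the Laplacian \cite{KN}. It is also false in dimension three, even for $W=0$ and H\"older continuous $\sigma$ \cite{Mi}.
\end{rem}

\begin{rem}
Suppose that $\sigma$ is scalar and that $\{|x|\le r_2\}\subset D$. Put $m(r)=\max_{|x|\le r}|\psi|$. The compactness argument of Lemma \ref{lemtwo} turns Theorem \ref{theo2} into the inequality
\[
m(r)\le C_\varepsilon\, m(r_1)^{\vartheta-\varepsilon}m(r_2)^{1-\vartheta+\varepsilon},\qquad
\vartheta=\frac{\log(r_2/r)}{\log(r_2/r_1)},
\]
for fixed $0<r_1<r<r_2$ and $0<\varepsilon<\vartheta$. Thus Hadamard's three circles theorem holds with an arbitrarily small loss in the exponent. The constant does not depend on $\psi$ or on the number of channels.
\end{rem}

Because Theorem \ref{theo2} has no loss, it gives the following global result for Problem 1.

\begin{theo}\label{theo3}
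Let $(M_j,\sigma_j,v_j)$, $j=1,2$, be as in \eqref{equa} and satisfy \eqref{direig}. Let $\Gamma$ be an open arc of both boundaries, identified by a diffeomorphism, and suppose that $\Phi_1=\Phi_2$ on $\Gamma$. Then there is a quasiconformal homeomorphism $F:M_1\to M_2$, equal to the identity on $\Gamma$, such that
\[
F_*\sigma_1=c\,\sigma_2\quad\text{a.e.}
\]
for a positive scalar function $c$. Here $F_*\sigma=\big(DF\,\sigma\,DF^t/|\det DF|\big)\circ F^{-1}$.
\end{theo}

\begin{cor}\label{cor1}
Let $D_1,D_2\subset\R^2$ be bounded connected smooth domains which lie on the same side of a common boundary arc $\Gamma$. Let them carry scalar conductivities $\sigma_j$ and potentials $v_j\in L^p(D_j,M_n(\C))$ satisfying \eqref{direig}. If $\Phi_1=\Phi_2$ on $\Gamma$, then $D_1=D_2$.
\end{cor}

In particular, measurements at one frequency on one arc determine the inaccessible boundary and all sound-soft obstacles, although the surrounding medium is unknown and merely measurable.

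We do not solve Problem 1 completely. Theorem \ref{theo3} gives the surface and the anisotropy, but the determination of $\det\sigma$ and $v$ in this generality is not proved here.
\smallskip

The main new step is Lemma \ref{lemkey}. If $W$ is small, a suitably chosen real linear combination of the components of $\psi$ has no relatively compact nodal domain. The proof uses the weak type inequality for the maximal function in the \emph{angle} which defines the combination. The lemma holds for any number of components, so we may append to $\psi$ two further channels, built from solutions of the scalar equation. A count of nodal lines then gives a substitute for a Carleman estimate (Proposition \ref{propcar}).

The use of planar nodal domains to control a potential was suggested by the real scalar argument of \cite{LMNN} and by the area bound of \cite{CM}. Lemma \ref{lembar} is a variant of the subexponential asymptotics of \cite{AP}. The expansion of the Green function in section \ref{secinv} follows the method of common bases for separately harmonic functions \cite{Z}; this method is applied to smooth metrics in dimension at least three in \cite{O}.

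Theorems \ref{theo1} and \ref{theo2} are proved in section \ref{secuc}. Theorem \ref{theo3} and Corollary \ref{cor1} are proved in section \ref{secinv}.

\section{Relation with the 3D equation}\label{sec3d}

We indicate how \eqref{equa} arises from the modal reduction described in \cite[Section 2]{NS}. In a waveguide $D\times[0,H]$, the acoustic pressure at frequency $\omega$ satisfies
\[
-\dv(\rho^{-1}\nabla P)-\omega^2\kappa P=0 .
\]
Let the density $\rho=\rho(x)$ depend on the horizontal variables. Let the compressibility $\kappa(x,z)$ be bounded, and complex if there is absorption. Expand $P$ in the real orthonormal eigenfunctions $\phi_j$ of $-d^2/dz^2$, with eigenvalues $\lambda_j$, and retain $n$ modes. The result is \eqref{equa} with
\[
\sigma=\rho^{-1},\qquad v_{ij}(x)=\frac{\lambda_i\delta_{ij}}{\rho(x)}-\omega^2\int_0^H\kappa(x,z)\phi_i(z)\phi_j(z)\,dz .
\]
For smooth $\rho$, the substitution $\psi\mapsto\sqrt\sigma\,\psi$ leads to the equation of \cite{NS}. For discontinuous $\rho$ this substitution is not available. Our results apply to every such truncation; we make no claim about the untruncated equation.

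\section{Preliminaries}\label{secpre}

We identify $\R^2$ with $\C$. We write $B_r=\{|z|<r\}$, and $\lambda B$ for the disc concentric with $B$ and $\lambda$ times larger. We put $\langle f\rangle_{s,B}=(|B|^{-1}\int_B|f|^s)^{1/s}$. Since $\sigma$ is real, in \eqref{ineq} we may regard $\psi$ as $\R^m$-valued.

\subsection*{Quasiconformal maps}
We use the following standard facts \cite{AIM}. Let $\mathcal C$ and $\mathcal S$ be the Cauchy and Beurling transforms, and let $k_0<1$. There is $r_0>2$ such that $k_0\|\mathcal S\|_{L^{r_0}\to L^{r_0}}<1$. If $|\mu|\le k_0$ and $\mu=0$ outside $B_2$, then
\[
\chi=z+\mathcal C(I-\mu\mathcal S)^{-1}\mu
\]
is a homeomorphism of $\C$ solving $\chi_{\bar z}=\mu\chi_z$. We call it a \emph{principal map}. It satisfies $\|\chi-z\|_\infty\le C\|\mu\|_{L^{r_0}}$. For fixed $k_0$ the principal maps form a compact family, and with $K=(1+k_0)/(1-k_0)$,
\begin{equation}\label{holder}
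C_0^{-1}|z-z'|^K\le|\chi(z)-\chi(z')|\le C_0|z-z'|^{1/K},\qquad z,z'\in \bar B_2 .
\end{equation}
Every $H^1_{\rm loc}$ solution of $f_{\bar z}=\mu f_z$ on an open set is $H\circ\chi$ with $H$ holomorphic.

For any conductivity $\sigma$ there are local quasiconformal coordinates $\xi$ in which $\xi_*\sigma$ is a scalar function $\gamma$, with $\Lambda^{-1}\le\gamma\le\Lambda$ (see \cite{ALP}). These coordinates form the complex structure of $\sigma$. They preserve $H^1_{\rm loc}$, null sets and vanishing to infinite order.

In these coordinates $W$ is replaced by $\tilde W=(W/J_\xi)\circ\xi^{-1}$, where $J_\xi$ is the Jacobian, and $\int\tilde W^s=\int W^sJ_\xi^{1-s}$. The higher integrability of $J_{\xi^{-1}}$ gives $J_\xi^{-\delta}\in L^1_{\rm loc}$ for some $\delta>0$. By H\"older's inequality, $\tilde W\in L^s_{\rm loc}$ for some $s>1$. Hence it suffices to prove Theorems \ref{theo1} and \ref{theo2} for
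\[
L_0=-\dv(\gamma\nabla\,\cdot\,),\qquad \Lambda^{-1}\le\gamma\le\Lambda .
\]

\subsection*{Local estimates}
We decrease $p$ so that $1<p<2$ and Meyers' estimate \cite{Me} holds with exponent $2p$. Then, for $1<s\le p$, $\alpha=1-1/s$ and every disc $B$ of radius $r$,
\begin{equation}\label{local}
\sup_B|u|+r^\alpha[u]_{C^\alpha(B)}+r\langle\nabla u\rangle_{2s,B}\le C\langle u\rangle_{2,2B}+Cr^2\langle L_0u\rangle_{s,2B},
\end{equation}
where $C=C(\Lambda,s)$. The same holds for $\R^m$-valued $u$, with a constant independent of $m$: apply the scalar estimate to $g\cdot u$ and average over a standard Gaussian vector $g$. If $\psi$ satisfies \eqref{ineq}, then $W\psi\in L^s_{\rm loc}$ for $s<p$. So $\psi$ is continuous, and $L_0\psi\in L^p_{\rm loc}$.

We need cut-off functions adapted to $L_0$. Given a disc $B$ of radius $r$, let $h$ be equal to $1$ on $\frac12B$, equal to $0$ outside $B$, and a solution of $L_0h=0$ in between. Put $\zeta_B=\Theta(h)$, where $\Theta:\R\to[0,1]$ is smooth, $\Theta=0$ on $(-\infty,\frac13]$ and $\Theta=1$ on $[\frac23,\infty)$.

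By the boundary H\"older estimate, the set $\{\frac13\le h\le\frac23\}$ stays at distance at least $cr$ from the two circles. Moreover $L_0\zeta_B=-\Theta''(h)\gamma|\nabla h|^2$. By \eqref{local}, the $L^p$ norms of $|\nabla\zeta_B|^2$ and $L_0\zeta_B$ are therefore at most $Cr^{2/p-2}$. The commutator
\[
[L_0,\zeta_B]u=uL_0\zeta_B-2\gamma\nabla\zeta_B\cdot\nabla u
\]
is supported in $\bar B\setminus\frac12B$. If $|L_0u|\le W|u|$ in $2B\setminus\frac14B$, with $r\le1$ and $\|W\|_{L^p}\le1$, then \eqref{local} gives
\begin{equation}\label{comm}
\|[L_0,\zeta_B]u\|_{L^p}\le Cr^{-2}\sup_{2B\setminus\frac14B}|u| .
\end{equation}

\subsection*{Scalar comparison solutions}
In the rest of this section $\gamma$ is defined on $\C$ and equals $1$ outside $B_2$. We call $f=u+iu^*$ \emph{$\gamma$-holomorphic} if $u,u^*\in H^1_{\rm loc}$ are real and $u^*_{\bar z}=i\gamma u_{\bar z}$. Equivalently, $f_{\bar z}=\nu\overline{f_z}$ with $\nu=(1-\gamma)/(1+\gamma)$. In this case $L_0u=0$.

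We take $K=\Lambda^2$ in \eqref{holder}, and for $0<\varepsilon\le1$ we put
\[
d_-(t)=\max(t-\varepsilon,\ C_0^{-1}t^K),\qquad d_+(t)=\min(t+\varepsilon,\ C_0t^{1/K}).
\]

\begin{lem}\label{lembar}
There is an absolute constant $R>2$ with the following property. For $x_0\in B_2\setminus\{0\}$ and an integer $N\ge2$, there is a solution $Z:\C\setminus\{x_0\}\to\R^2$ of $L_0Z=0$ such that, for every $e\in\R^2\setminus\{0\}$:
\begin{itemize}
\item[(i)] near the origin, $e\cdot Z=\Ree\,\xi^N$, where $\xi$ is a local homeomorphism and $\xi(0)=0$;
\item[(ii)] $e\cdot Z$ has exactly $2N-2$ zeros on $\partial B_R$.
\end{itemize}
Moreover, for every $\varepsilon$ there is $C_\varepsilon$, independent of $N$ and $x_0$, such that
\begin{equation}\label{estZ}
C_\varepsilon^{-1}d_-(|z|)^N\le|Z(z)|\le C_\varepsilon|z-x_0|^{-K}d_+(|z|)^N,\qquad z\in B_2\setminus\{x_0\}.
\end{equation}
\end{lem}

\begin{proof}
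We first construct $\gamma$-holomorphic functions $f_c$ on $\C\setminus\{x_0\}$, depending $\R$-linearly on $c\in\C$, of the form
\begin{equation}\label{form}
f_c=c\,\frac{(\chi-\chi(0))^N}{\chi-\chi(x_0)},
\end{equation}
where $\chi$ is a principal map depending on $c$.

Suppose first that $\gamma=1$ near $0$ and near $x_0$. Let $Q=P+a/(z-x_0)$, where $P$ is a polynomial of degree at most $N-1$. The equation $h=\nu\overline{(Q'+\mathcal Sh)}$ has a unique solution in $L^{r_0}$, and $f=Q+\mathcal Ch$ is $\gamma$-holomorphic off $x_0$. These functions form a real space of dimension $2N+2$. Those which vanish to order $N$ at $0$ form a subspace of dimension at least $2$.

A non-zero element of this subspace is $H\circ\chi$, with $\chi$ principal and conformal near $0$ and $x_0$. The function $H$ is rational. Its only possible poles have orders at most $N-1$ at infinity and $1$ at $\chi(x_0)$, and it has a zero of order at least $N$ at $\chi(0)$. Hence $f$ has the form \eqref{form} with $c\neq0$. The linear map $f\mapsto c=\lim_{z\to\infty}f/z^{N-1}$ is therefore an isomorphism of the subspace onto $\C$.

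In general, replace $\gamma$ by $1$ on discs of radius $1/j$ around $0$ and $x_0$, and let $j\to\infty$. By compactness of principal maps, $f_1$ and $f_i$ converge along a subsequence, locally uniformly and weakly in $H^1_{\rm loc}$ off $x_0$. Hence all $f_c$ converge. The limits are $\gamma$-holomorphic and again have the form \eqref{form}.

Put $Z=(\Ree f_1,\Ree f_i)$. Then $e\cdot Z=\Ree f_c$ with $c=e_1+ie_2$, and (i) follows from \eqref{form}. By the area theorem, $|\chi|\le4$ on $B_2$, while $\chi=z+O(1/z)$ and $\chi'=1+O(1/z^2)$ with absolute constants. So for an absolute $R$,
\[
\Ree\frac{zf_c'}{f_c}\ge\frac34N-\frac54>0\qquad\text{on }\partial B_R .
\]
Thus $\arg f_c$ increases strictly along this circle, by $2\pi(N-1)$ in total. This gives (ii).

To prove \eqref{estZ}, choose a smooth $\gamma_0$ with values in $[\Lambda^{-1},\Lambda]$, equal to $1$ outside $B_2$ and close to $\gamma$ in $L^{r_0}$. Write $f_c=u+iu^*$ and put $\tilde f=\gamma_0u+iu^*$. Then
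\[
\tilde f_{\bar z}=(\gamma_0-\gamma)u_{\bar z}+u\,\partial_{\bar z}\gamma_0,\qquad
\tilde f_z=(\gamma_0+\gamma)u_z+u\,\partial_z\gamma_0 .
\]
Since $|u_{\bar z}|=|u_z|$, we have $\tilde f_{\bar z}=\mu\tilde f_z+b\tilde f$ for measurable $\mu,b$ with
\[
|\mu|\le\frac{|\gamma-\gamma_0|}{\gamma+\gamma_0},\qquad |b|\le C|\nabla\gamma_0| .
\]
Put $\ell=\mathcal C(I-\mu\mathcal S)^{-1}b$. Then $e^{-\ell}\tilde f=H\circ\tilde\chi$, where $\tilde\chi$ is the principal map of $\mu$ and $H$ is holomorphic off $\tilde\chi(x_0)$. We fix $\gamma_0$, independently of $c$, $N$ and $x_0$, so that $|\tilde\chi-z|\le\varepsilon/2$. Then $|\ell|\le C_\varepsilon$, and $\ell\to0$ at infinity.

The functions $\tilde f$ and $f_c$ have comparable moduli and the same winding numbers, and they agree near infinity. Therefore $H\circ\tilde\chi$ is the right side of \eqref{form} with $\tilde\chi$ in place of $\chi$. By \eqref{holder}, the bounds \eqref{estZ} hold for $|f_c|$ whenever $|c|=1$.

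The upper bound for $|Z|$ follows at once. For the lower bound, given $z$, use linearity to choose $|c|=1$ such that $f_c(z)$ is real. Then $|Z(z)|\ge|f_c(z)|$.
\end{proof}

\subsection*{Nodal domains of real projections}
Put $D_0=B_{R+1}$. We say that a continuous real function $w$ on $D_0$ has \emph{property} (P) if $w\equiv0$ in every simply connected domain $\Omega\Subset D_0$ such that $w=0$ on $\partial\Omega$.

\begin{lem}\label{lemkey}
There is $\eta=\eta(\Lambda,p)\in(0,1)$ with the following property. Let $\Psi\in H^1_{\rm loc}(D_0,\R^m)$ satisfy $|L_0\Psi|\le W|\Psi|$, where $\|W\|_{L^p(D_0)}\le\eta$. Let $Y\subset\R^m$ be a proper subspace. Then there is $e\in\R^m\setminus Y$ such that $e\cdot\Psi$ has property {\rm(P)}.
\end{lem}

\begin{proof}
Put $q=(1+p)/2$. All constants depend only on $\Lambda$ and $p$.
\smallskip

\emph{Step 1: reduction to two components.} Let $g_1,g_2$ be independent standard Gaussian vectors in $\R^m$, and let $g=g_1+ig_2$. For a unit vector $y\in\R^m$, the variable $g\cdot y$ is a complex Gaussian, so $|g\cdot y|$ has finite moments of all orders greater than $-2$. Since $p<2$, H\"older's inequality gives
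\[
\mathbb E\,\frac{|g\cdot y'|^p}{|g\cdot y|^p}\le C\qquad\text{for all unit vectors } y,y' .
\]
Put $u=g\cdot\Psi$. Let $W_1=|L_0u|/|u|$ where $u\ne0$, and $W_1=0$ elsewhere in $\C$. Then $\mathbb E\|W_1\|^p_{L^p}\le C\eta^p$. Almost surely, $u\neq0$ a.e. on $\{\Psi\ne0\}$. Also $L_0\Psi=0$ a.e. on $\{\Psi=0\}$. We can therefore fix $g$, with $g_1\notin Y$, such that
\[
|L_0u|\le W_1|u|,\qquad\|W_1\|_{L^p}\le C\eta .
\]

\emph{Step 2: choice of the angle.} Let $W_*(x)$ be the supremum of $\langle W_1\rangle_{q,B}$ over all discs containing $x$. Since $q<p$, the maximal theorem gives $\int_{D_0}W_*\le C\eta$.

On $\{u\ne0\}$ put $\beta=\arg u+\pi/2\in\R/\pi\mathbb Z$. Let $\lambda$ be the image of the measure $W_*\,dx$ under $\beta$; its mass is at most $C\eta$. The functions
\[
w_\theta=\Ree(e^{-i\theta}u)=(g_1\cos\theta+g_2\sin\theta)\cdot\Psi
\]
satisfy $|w_\theta|=|u|\,|\sin(\theta-\beta)|$. Apply the weak type $(1,1)$ inequality to the maximal function of $\lambda$ on the circle. It shows that, for $\theta$ outside a set of measure at most $C\sqrt\eta$,
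\begin{equation}\label{good}
\int_{\{u\ne0,\ |w_\theta|\le\delta|u|\}}W_*\,dx\le\sqrt\eta\,\delta\qquad\text{for all }\delta>0 .
\end{equation}
At most one $\theta\in\R/\pi\mathbb Z$ has $g_1\cos\theta+g_2\sin\theta\in Y$. For small $\eta$ we may thus fix $\theta$ such that \eqref{good} holds and $e=g_1\cos\theta+g_2\sin\theta\notin Y$. Write $w=w_\theta$.
\smallskip

\emph{Step 3: an inequality for $w$ alone.} We claim that, for every disc $B$ of radius $r$ with $2B\Subset D_0$,
\begin{equation}\label{ball}
S(B):=r^2\langle L_0w\rangle_{q,B}\le C\sqrt\eta\,\sup_{2B}|w| .
\end{equation}
We may assume that $u\not\equiv0$ in $2B$. Put $\bar W=\langle W_1\rangle_{q,2B}$. Then $W_*\ge\bar W$ on $2B$, and $r^2\bar W\le C$.

Let $x'$ maximize $\dist(x,\partial(2B))^2|u(x)|$ over $2B$, and put $d=\dist(x',\partial(2B))$. Then
\[
r^2\sup_B|u|\le d^2|u(x')|,\qquad |u|\le4|u(x')|\ \text{ on } B(x',d/2).
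\]
Moreover, since $d\le2r$,
\[
d^2\langle W_1\rangle_{q,B(x',d/2)}\le Cd^{2-2/q}r^{2/q}\bar W\le C .
\]
The H\"older bound in \eqref{local} now gives $|u|\ge|u(x')|/2$ on a disc $B'=B(x',c_1d)\subset2B$, where $c_1=c_1(\Lambda,p)>0$.

This disc lies in the domain of integration of \eqref{good} whenever $\delta>2\sup_{2B}|w|/|u(x')|$. Hence
\[
\pi c_1^2d^2\,\bar W\,|u(x')|\le2\sqrt\eta\,\sup_{2B}|w| .
\]
Since $S(B)\le Cr^2\bar W\sup_B|u|$, this proves \eqref{ball}.
\smallskip

\emph{Step 4: property} (P). Let $\Omega\Subset D_0$ be simply connected, with $w=0$ on $\partial\Omega$. Then $w\in H^1_0(\Omega)$. We use Ancona's form of Hardy's inequality \cite{An}, valid in every simply connected proper subdomain of the plane:
\begin{equation}\label{hardy}
\int_\Omega\frac{w^2}{\dist(x,\partial\Omega)^2}\,dx\le16\int_\Omega|\nabla w|^2\,dx .
\end{equation}
Take a Whitney covering of $\Omega$ by discs $Q_i=B(x_i,\dist(x_i,\partial\Omega)/20)$, such that each $4Q_i$ meets a bounded number of the discs $4Q_j$. Put $m_i=\sup_{Q_i}|w|$ and $X=\sum m_i^2$. By \eqref{local} and \eqref{hardy},
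\[
X\le C\int_\Omega|\nabla w|^2+C\sum_iS(2Q_i)^2 .
\]
The last sum is finite, because $S(2Q_i)\le C\|L_0w\|_{L^q(2Q_i)}$ and $q\le2$. So $X<\infty$. By \eqref{ball}, that sum is at most $C\eta X$. Using \eqref{ball} once more, we find
\[
\int_\Omega|\nabla w|^2\le\Lambda\int_\Omega|w||L_0w|\le C\sum_im_iS(Q_i)\le C\sqrt\eta\,X .
\]
Thus $X\le C\sqrt\eta\,X$. If $\eta$ is small, then $X=0$.
\end{proof}

\begin{lem}\label{lemsturm}
Let $w$ have property {\rm(P)}. Suppose that $w=\Ree\,\xi^N$ near $0$, where $\xi$ is a local homeomorphism and $\xi(0)=0$. Then $w$ has at least $2N$ zeros on $\partial B_R$.
\end{lem}

\begin{proof}
Near $0$, the set $\{w\ne0\}$ consists of $2N$ sectors with alternating signs. Let $O$ be the component of $\{w\ne0\}$ containing one of them. Suppose that $O\subset B_R$. The complement of the unbounded component of $\C\setminus O$ is then a simply connected domain $\Omega$, with $O\subset\Omega\subset B_R$ and $\partial\Omega\subset\partial O$. This contradicts (P).

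So for each sector there is a simple arc from $0$ to $\partial B_R$ in $\bar B_R$, starting in that sector, on which $w\neq0$ except at $0$. Arcs of opposite signs meet only at $0$. If two arcs of the same sign met elsewhere, their union would contain a Jordan curve enclosing the beginning of an arc of the opposite sign. That arc could not reach $\partial B_R$.

Hence the arcs are disjoint except at $0$. Their endpoints have the same cyclic order as the sectors, and $w$ alternates in sign at these $2N$ points.
\end{proof}

\section{Proofs of Theorems \ref{theo1} and \ref{theo2}}\label{secuc}

Both theorems follow from one weighted estimate.

\begin{prop}\label{propcar}
Let $\gamma=1$ outside $B_2$. Let $\psi\in H^1(\C,\R^m)$ and $0\le E\in L^p$ have compact support in $B_2\setminus\{0\}$, and suppose that
\[
|L_0\psi|\le W|\psi|+E,\qquad\|W\|_{L^p}\le\eta/3 .
\]
Let $B=B(x_0,\rho)$ satisfy $2B\subset B_2\setminus\{0\}$ and $E=0$ on $B$. Then for all $N\ge2$ and $0<\varepsilon\le1$,
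\begin{equation}\label{carl}
\inf_B|\psi|\le C_\varepsilon\,\rho^{-K-2}\,d_+(|x_0|+2\rho)^N\,\big\|\,d_-(|z|)^{-N}E\,\big\|_{L^p},
\end{equation}
where $C_\varepsilon$ depends only on $\varepsilon$, $\gamma$, $\Lambda$ and $p$.
\end{prop}

\begin{proof}
Take $Z$ from Lemma \ref{lembar} and put $\tilde Z=(1-\zeta_B)Z$. Then $L_0\tilde Z$ is supported in $\bar B$. By \eqref{comm} and \eqref{estZ},
\[
\|L_0\tilde Z\|_{L^p}\le a:=C_\varepsilon\rho^{-K-2}d_+(|x_0|+2\rho)^N .
\]
Assume that $m_0=\inf_B|\psi|>0$, and take any $\tau>3\eta^{-1}\|E/|Z|\|_{L^p}$. The function $\Psi=(\psi,\tau\tilde Z)$, with values in $\R^{m+2}$, satisfies
\[
|L_0\Psi|\le\Big(W+\frac{E}{\tau|Z|}+\frac{\tau|L_0\tilde Z|}{m_0}\Big)|\Psi| .
\]
Indeed, $\tau\tilde Z$ dominates the error $E$, and $\psi$ dominates the error made by cutting off the pole of $Z$.

Suppose that $\tau a\le\eta m_0/3$. Then Lemma \ref{lemkey} applies with $Y=\R^m\times\{0\}$. It gives a function $w=e'\cdot\psi+\tau e\cdot\tilde Z$, with $e\neq0$, which has property (P). Near $0$ and on $\partial B_R$ we have $w=\tau e\cdot Z$. By Lemma \ref{lembar}(i) and Lemma \ref{lemsturm}, $w$ has at least $2N$ zeros on $\partial B_R$. This contradicts Lemma \ref{lembar}(ii).

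Hence $m_0\le3\tau a/\eta$. Letting $\tau$ decrease to its lower bound and using \eqref{estZ}, we obtain \eqref{carl}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1}]
As explained in section \ref{secpre}, we may assume that $\sigma=\gamma$ is scalar. Let $\psi$ vanish to infinite order at $a$. Rescale $B(a,2\rho_0)\Subset D$ to $B_2$. This multiplies $\|W\|_{L^p}$ by $\rho_0^{2-2/p}$, so we can arrange that $\|W\|_{L^p(B_2)}\le\eta/3$. The radius $\rho_0$ can be chosen uniformly for $a$ in a compact subset of $D$. Redefine $\gamma=1$ and $W=0$ outside $B_2$.

Take $\varepsilon=1$, and fix $t_0=t_0(\Lambda)\in(0,\frac12)$ with $d_+(t_0)<d_-(\frac12)$. Let $B=B(x_0,\rho)$ satisfy $2B\Subset B_{t_0}\setminus\{0\}$. For small $r$, apply Proposition \ref{propcar} to $(\zeta_{B_1}-\zeta_{B_r})\psi$, with
\[
E=|[L_0,\zeta_{B_1}]\psi|+|[L_0,\zeta_{B_r}]\psi| .
\]
By \eqref{comm}, the second term contributes at most $C_Nr^{-KN-2}\sup_{B_{2r}}|\psi|$ to the norm in \eqref{carl}. For fixed $N$ this tends to $0$ as $r\to0$. Therefore
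\[
\inf_B|\psi|\le C\rho^{-K-2}\big(d_+(t_0)/d_-(\tfrac12)\big)^N\sup_{B_2}|\psi| .
\]
Letting $N\to\infty$ gives $\inf_B|\psi|=0$. Since $B$ is arbitrary and $\psi$ is continuous, $\psi=0$ in $B_{t_0}$.

In the original variables, $\psi=0$ in $B(a,t_0\rho_0)$. As $\rho_0$ is locally uniform, the set of points where $\psi$ vanishes to infinite order is both open and closed in $D$. This proves the first assertion.

If $\psi$ vanishes on a set of positive measure, let $a$ be a density point of that set. Every point of $B(a,r)$ is within distance $o(r)$ of a zero. By \eqref{local},
\[
\sup_{B(a,r)}|\psi|\le o(1)\sup_{B(a,4r)}|\psi|\qquad\text{as } r\to0 .
\]
Iterating, we see that $\psi$ vanishes to infinite order at $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
We may again assume that $\sigma=\gamma$ is scalar. The function $\varphi$ is upper semicontinuous. Suppose that the conclusion fails. Then there are a closed disc and a harmonic polynomial $h$ such that $\varphi\le h$ on the boundary of the disc and $\varphi>h$ somewhere inside. For small $\delta>0$, the function $\varphi-h+\delta|z|^2$ has an interior maximum at a point $x_0$. Taylor's formula and a small perturbation give a quadratic polynomial $P$, with $\Delta P<0$ and non-degenerate Hessian, such that $\varphi-P$ has a strict local maximum at $x_0$.

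We first remove the possibility that $\nabla P(x_0)=0$, by a standard device from the theory of viscosity solutions (compare \cite{JLM}). For small $y$, the function $\varphi-P(\cdot-y)$ attains its maximum over a fixed small disc around $x_0$ at an interior point $x_y$. Suppose that $\nabla P(x_y-y)=0$ for all small $y$. Then $x_y=x_0+y$, and hence
\[
\varphi(x')-\varphi(x)\le P(x_0+x'-x)-P(x_0)=O(|x'-x|^2)
\]
for $x,x'$ near $x_0$. So $\varphi$ is constant near $x_0$ and $P$ has a local minimum there, which contradicts $\Delta P<0$. After translating $P$ and changing $x_0$, we may thus assume that $\varphi-P$ has a finite local maximum at $x_0$ and that $\nabla P(x_0)\neq0$.

Write $P=P(x_0)+\Ree g-\delta'|z-x_0|^2$, where $\delta'>0$, $g$ is holomorphic, $g(x_0)=0$ and $g'(x_0)\ne0$. Take $e^g$ as the new coordinate $z$, and multiply $\psi_k$ by $e^{-t_k\varphi(x_0)}$. The form of \eqref{ineq} is preserved. For some $\kappa>0$ and $0<r<\frac18$ we now have
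\begin{equation}\label{touch}
\varphi(1)=0,\qquad\varphi(z)\le\log|z|-\kappa|z-1|^2\quad\text{for }|z-1|\le2r .
\end{equation}
Decrease $r$ so that $\|W\|_{L^p(B(1,2r))}\le\eta/3$, and redefine $\gamma=1$, $W=0$ outside $B(1,2r)$.

Let $\varepsilon$ be much smaller than $r$. In what follows $C$ is independent of $\varepsilon$, and $k$ is large depending on $\varepsilon$. By \eqref{defphi}, \eqref{touch} and compactness,
\begin{equation}\label{upper}
|\psi_k(z)|\le\exp\big(t_k(\log|z|-\kappa|z-1|^2+\varepsilon)\big),\qquad|z-1|\le2r .
\end{equation}
Put $\zeta=\zeta_{B(1,r)}$, $E_k=|[L_0,\zeta]\psi_k|$ and $N_k=\lceil t_k\rceil$. Cover the annulus $r/2\le|z-1|\le r$ by discs of radius $\varepsilon$, and use \eqref{local} and \eqref{upper} on each of them. This gives
\[
\|d_-(|z|)^{-N_k}E_k\|_{L^p}\le\exp\big(t_k(C\varepsilon-\kappa r^2/4)\big).
\]

Since $\varphi(1)=0$, along a subsequence there are points $x_k\to1$ with $|\psi_k(x_k)|\ge e^{-\varepsilon t_k}$. Let $\alpha=1-1/p$. By \eqref{local} and \eqref{upper}, the $C^\alpha$ seminorm of $\psi_k$ on $B(1,2\varepsilon)$ is at most $C_\varepsilon e^{5\varepsilon t_k}$. Hence $|\psi_k|\ge\frac12e^{-\varepsilon t_k}$ on $B(x_k,\rho_k)$, where $\rho_k=e^{-7\varepsilon t_k/\alpha}$.

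Apply Proposition \ref{propcar} to $\zeta\psi_k$ and this disc. Both $\rho_k^{-K-2}$ and $d_+(|x_k|+2\rho_k)^{N_k}$ are at most $e^{C\varepsilon t_k}$. Taking logarithms, dividing by $t_k$ and letting $k\to\infty$, we obtain
\[
-\varepsilon\le C\varepsilon-\kappa r^2/4 .
\]
This is false for small $\varepsilon$.
\end{proof}

\section{Proofs of Theorem \ref{theo3} and Corollary \ref{cor1}}\label{secinv}

\subsection*{Passage to interior data}
Fix an open arc $\Gamma'\Subset\Gamma$. Use collar coordinates $(x_1,x_2)$ on both surfaces, with $x_1$ a common parameter on $\Gamma$ and $x_2\le0$ on $M_j$. Let $b\ge0$ be smooth, with $\{b>0\}=\Gamma'$. Attach to each $M_j$ the closure of the cap
\[
U=\{0<x_2<\delta b(x_1)\},
\]
with the Euclidean metric, $\sigma_j=I$ and $v_j=0$ there. Call the resulting surface $\tilde M_j$.

For small $\delta$, condition \eqref{direig} holds on $\tilde M_j$. Otherwise there would be null solutions, normalized in $L^2$, for a sequence $\delta\to0$. By G\aa rding's inequality they are bounded in $H^1$, and a subsequence converges to a non-zero null solution in $H^1_0(M_j)$. By the Fredholm alternative, $L_j$ and its transpose $L_j^t$ therefore have Dirichlet inverses on $\tilde M_j$.

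For $f\in L^2(U,\C^n)$ we have $L_1^{-1}f=L_2^{-1}f$ in $U$. Indeed, the trace of $L_1^{-1}f$ on $\partial M_1$ is supported in $\overline{\Gamma'}$. Keep this function in $U$, and continue it to $M_2$ by the solution of $L_2\psi=0$ with the same trace. Since $\Phi_1=\Phi_2$, the result satisfies the weak equation defining $L_2^{-1}f$.

Hence the two Green matrices have a common restriction $G(x,y)$ to $U\times U$. It is smooth off the diagonal and has the singularity $-(2\pi)^{-1}\log|x-y|\,I$.

Let $X_j$ be the double of $\tilde M_j$, with reflection $\iota_j$ and evenly reflected coefficients. Give it the complex structure of the conductivity, oriented so that $x_1+ix_2$ is holomorphic in $U$. Then $X_j$ is a compact connected Riemann surface, and $\iota_j$ is antiholomorphic with fixed set $\partial\tilde M_j$. A solution which vanishes on $\partial\tilde M_j$ extends across this boundary by odd reflection.

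\subsection*{Determination of harmonic measures}
Let $A,A'\subset U$ be disjoint closed discs. Let $\theta_j$ be the continuous function on $X_j$ which equals $0$ on $A\cup\iota_jA$, equals $1$ on $A'\cup\iota_jA'$, and is harmonic elsewhere. It is invariant under $\iota_j$.

\begin{lem}\label{lemtwo}
Let $u\in H^1_0(\tilde M_j,\C^n)$ be continuous and solve $L_ju=0$, or $L_j^tu=0$, outside $A'$. Suppose that $\|u\|_{L^2(A)}\le1$ and $\sup|u|\le e^t$, where $t\ge0$. Then, for every $\varepsilon>0$,
\[
|u|\le C_\varepsilon e^{t(\theta_j+\varepsilon)}\quad\text{on }\tilde M_j,
\]
with $C_\varepsilon$ independent of $u$ and $t$.
\end{lem}

\begin{proof}
Otherwise there are $u_k$, $t_k$ and $x_k\to x$ such that $|u_k(x_k)|>ke^{t_k(\theta_j(x_k)+\varepsilon)}$. Necessarily $t_k\to\infty$. Extend $u_k$ oddly to $X_j$ and define $\varphi$ by \eqref{defphi}. Then $\varphi(x)\ge\theta_j(x)+\varepsilon$.

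On the other hand, $\varphi\le1$ everywhere. By Theorem \ref{theo2}, $\varphi$ is subharmonic, or identically $-\infty$, outside $A'\cup\iota_jA'$. Since $u_k$ is harmonic in $A$, we have $\varphi\le0$ in the interior of $A\cup\iota_jA$. A disc is non-thin at its boundary points, so this inequality also holds on the boundary. The maximum principle gives $\varphi\le\theta_j$, a contradiction.
\end{proof}

\begin{lem}\label{lemtheta}
We have $\theta_1=\theta_2$ in $U$.
\end{lem}

\begin{proof}
Take the singular value decomposition
\[
G(x,y)=\sum_ks_k\,a_k(x)\,b_k(y)^t\qquad\text{in }L^2(A\times A'),
\]
where $s_k>0$, and $\{a_k\}$, $\{b_k\}$ are orthonormal in $L^2(A,\C^n)$, $L^2(A',\C^n)$. The kernel is smooth near $A\times A'$, so $\sum s_k^\varepsilon<\infty$ for every $\varepsilon>0$. Define
\[
u_k^j=s_k^{-1}L_j^{-1}(\bar b_k1_{A'}),\qquad w_k^j=s_k^{-1}(L_j^t)^{-1}(\bar a_k1_A).
\]
Then $u_k^j=a_k$ on $A$ and $w_k^j=b_k$ on $A'$. By \eqref{local} on the double, both functions are bounded by $C/s_k$. Lemma \ref{lemtwo}, used also with $A$ and $A'$ exchanged, gives
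\[
|u_k^j|\le C_\varepsilon s_k^{-\theta_j-\varepsilon},\qquad|w_k^j|\le C_\varepsilon s_k^{-1+\theta_j-\varepsilon}.
\]
Consequently, for $i,j\in\{1,2\}$, the series
\[
\mathcal K_{ij}(x,y)=\sum_ks_k\,u_k^i(x)\,w_k^j(y)^t
\]
converges locally uniformly on $\{\theta_i(x)<\theta_j(y)\}\subset\tilde M_i\times\tilde M_j$. On $U\times U$ its terms do not depend on $i,j$.

We claim that $\mathcal K_{11}(x,y)=G(x,y)$ whenever $x\in U$, $y\in U\setminus(A\cup A')$ and $\theta_1(x)<\theta_1(y)$. Let $G_1$ be the Green matrix of $\tilde M_1$.

First fix $x$ in the interior of $A$. The rows of $\mathcal K_{11}(x,\cdot)$ and $G_1(x,\cdot)$ solve the transposed equation in the connected set $\tilde M_1\setminus A$, and they agree on $A'$. By Theorem \ref{theo1}, they agree in all of $\tilde M_1\setminus A$.

Now fix $y\in U\setminus(A\cup A')$. The set $\{\theta_1<\theta_1(y)\}\subset\tilde M_1$ is connected, since by the minimum principle on $X_1$ each of its components contains $A$. The columns of $\mathcal K_{11}(\cdot,y)$ and $G_1(\cdot,y)$ solve $L_1\psi=0$ in this set, and they agree on $A$. A second use of Theorem \ref{theo1} proves the claim.

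Suppose that $\theta_1(y)\ne\theta_2(y)$ at some $y\in U$. Then $y\notin A\cup A'$. One of the series $\mathcal K_{12}$, $\mathcal K_{21}$ converges uniformly near $(y,y)$, so the common series is bounded there. Since $\theta_1$ is harmonic and non-constant near $y$, there are points $x\to y$ with $\theta_1(x)<\theta_1(y)$. At these points the series equals $G(x,y)$, which is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo3}]
For distinct $a,b\in U$, let $\phi^j_{a,b}$ be a solution on $X_j$ of
\[
\Delta\phi^j_{a,b}=\delta_a+\delta_{\iota_ja}-\delta_b-\delta_{\iota_jb},
\]
where the Laplacian is regarded as a measure. Then $\omega^j_{a,b}=\partial\phi^j_{a,b}$ is a meromorphic differential. Its poles are $a,\iota_ja,b,\iota_jb$, and they are simple.

The measure $\Delta\theta_j$ is the sum of $\mu_A-\mu_{A'}$ and its reflection. Here $\mu_A$ and $\mu_{A'}$ are positive measures on $\partial A$ and $\partial A'$, with the same non-zero mass. By Lemma \ref{lemtheta} they do not depend on $j$. Divide by this mass and shrink $A,A'$ to $a,b$. The normalized differentials $\partial\theta_j$ converge to $\omega^j_{a,b}$ in the sense of distributions. Therefore
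\begin{equation}\label{omega}
\omega^1_{a,b}=\omega^2_{a,b}\quad\text{in }U .
\end{equation}

We now recover the surface from its meromorphic functions, in the spirit of \cite{Be}. Fix distinct $a_0,b\in U$, and put
\[
f_a^j=\omega^j_{a,b}/\omega^j_{a_0,b},\qquad a\in U\setminus\{a_0,b\}.
\]
This function has poles at $a$ and $\iota_ja$. Its other poles lie in the finite set $\mathcal Z_j$ of zeros of $\omega^j_{a_0,b}$.

We claim that the functions $f_a^j$ generate over $\C$ the field $\mathcal M(X_j)$ of all meromorphic functions. The field which they generate is $\Pi^*\mathcal M(X')$, for a non-constant holomorphic map $\Pi$ of $X_j$ onto a compact Riemann surface $X'$. For all but finitely many $a\in U$, the point $\Pi(a)$ is a regular value outside $\Pi(\mathcal Z_j)$. Since $f_a^j$ has a pole at every point of the fibre through $a$, this fibre is contained in $\{a,\iota_ja\}$.

If $\deg\Pi>1$, it follows that $\Pi\circ\iota_j=\Pi$ in $U$. This is impossible, because one side is antiholomorphic and the other is holomorphic and non-constant. So $\deg\Pi=1$, and the claim holds.

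By \eqref{omega}, the fields $\mathcal M(X_1)$ and $\mathcal M(X_2)$ have the same restrictions to $U$. The resulting isomorphism of fields is induced by a biholomorphism $F:X_1\to X_2$. Meromorphic functions separate points, so $F$ is the identity on $U$.

Comparing the poles of $f_a^1=f_a^2\circ F$ with those of $f_a^2$, we get $F(\iota_1a)=\iota_2a$ for all but finitely many $a\in U$. Hence $F\circ\iota_1=\iota_2\circ F$ on $X_1$. It follows that $F$ maps $\partial\tilde M_1$ onto $\partial\tilde M_2$. Since it fixes $U$, it maps $\tilde M_1$ onto $\tilde M_2$.

Removing the cap, we obtain a homeomorphism $F:M_1\to M_2$ which fixes $\Gamma'$ pointwise and is conformal for the structures of $\sigma_1$ and $\sigma_2$. In the original coordinates, this means that $F$ is quasiconformal and that $F_*\sigma_1$ is a positive multiple of $\sigma_2$.

Finally, repeat the construction with a larger arc $\Gamma''\Subset\Gamma$, obtaining a map $F'$. Then $F^{-1}\circ F'$ is a conformal automorphism of $M_1$ which fixes $\Gamma'$ pointwise, so it is the identity. Hence $F$ fixes all of $\Gamma$.
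\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The conductivities are scalar and the domains lie on the same side of $\Gamma$. So the map $F:D_1\to D_2$ of Theorem \ref{theo3} is holomorphic in the usual sense. It is continuous up to $\Gamma$, and $F(z)=z$ there. By the reflection principle, $F(z)\equiv z$. Thus $D_1=D_2$.
\end{proof}

\end{document}
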